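# II₁ FACTORS WITH A PRESCRIBED NUMBER OF CARTAN SUBALGEBRAS

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every integer $n\geqslant 2$ we construct a II₁ factor which has exactly $n$ Cartan subalgebras, both up to unitary conjugacy and up to conjugacy by automorphisms. This solves a problem of Popa. More generally, to any finitely generated group $\Sigma<GL_m(\mathbb Z)$ we associate an explicit group measure space factor whose Cartan subalgebras are classified, up to unitary conjugacy, by the $\Sigma$-invariant subspaces of $\mathbb Q^m$.

## Introduction and statement of main results

A *Cartan subalgebra* of a II₁ factor $M$ is a maximal abelian subalgebra $A$ which is *regular*, in the sense that its normalizer $\mathcal N_M(A)$ generates $M$. By [FM77], choosing one amounts to presenting $M$ as the von Neumann algebra of a probability measure preserving (pmp) equivalence relation, twisted by a 2-cocycle. There are two natural ways to identify Cartan subalgebras $A$ and $B$:

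- They are *unitarily conjugate* if $B=uAu^*$ for a unitary $u\in M$.
- They are *conjugate by an automorphism* if $B=\theta(A)$ for some $\theta\in\mathrm{Aut}(M)$. This means that the associated twisted equivalence relations are isomorphic.

The free group factors have no Cartan subalgebra ([Vo96]). The first factors with exactly one, up to unitary conjugacy, were found in [OP10a], and all free ergodic pmp actions of non-abelian free groups give such factors ([PV14]). In the other direction, factors with two Cartan subalgebras that are not conjugate by an automorphism were constructed in [CJ82] and [OP10b], and factors with uncountably many in [SV12].

Popa asked for factors having exactly $n$ unitary conjugacy classes of Cartan subalgebras, for some given $n\geqslant 2$ ([Po13]). The closest result known to us is due to Krogager and Vaes ([KV17]). They constructed factors with exactly two *group measure space* Cartan subalgebras up to unitary conjugacy, and factors with exactly $n$ such subalgebras up to automorphisms. Their argument uses the dual coaction of a crossed product decomposition, which a general Cartan subalgebra does not provide. To our knowledge, no factor was known for which the number of classes of all Cartan subalgebras is at least two and at most countable.

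Our first result solves Popa's problem for every $n$.

**Theorem A.** *For every integer $n\geqslant 2$ there is a separable II₁ factor which has exactly $n$ Cartan subalgebras up to unitary conjugacy.*

*Moreover, no two of these $n$ subalgebras are conjugate by an automorphism.*

The factors are variants of those in [OP10b] and [SV12]. Fix integers $m\geqslant 1$ and $d\geqslant 2m+1$, and a finitely generated group $\Sigma<GL_m(\mathbb Z)$. Writing $\mathbb Z_3$ for the 3-adic integers, put
$$H=\mathbb Z^d\otimes\mathbb Z^m,\qquad K=H\otimes\mathbb Z_3,\qquad \Omega=SL_2(\mathbb Z_3).$$
Let $\Gamma<SL_2(\mathbb Z)$ be a non-abelian free group with a surjective homomorphism $\rho:\Gamma\to SL_d(\mathbb Z)\times\Sigma$ whose kernel is dense in $\Omega$. An explicit choice is given before the proof of Theorem B. The group $\Gamma$ acts on $H$ and $K$ through $\rho$, and $H\rtimes\Gamma$ acts on $K\times\Omega$ by $(h,g)\cdot(x,\omega)=(h+gx,g\omega)$. This action is free and ergodic for the Haar measure, so
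$$M=L^\infty(K\times\Omega)\rtimes(H\rtimes\Gamma)$$
is a II₁ factor. For a subspace $V\subset\mathbb Q^m$, let $H_V=\mathbb Z^d\otimes(V\cap\mathbb Z^m)$, let $K_V$ be its closure in $K$, and put
$$A_V=L(H_V)\vee L^\infty(K/K_V\times\Omega)\subset M.$$

**Theorem B.** *The map $V\mapsto A_V$ induces a bijection from the set of $\Sigma$-invariant subspaces of $\mathbb Q^m$ onto the set of unitary conjugacy classes of Cartan subalgebras of $M$.*

For instance, when $m=1$ and $d=3$ the only Cartan subalgebras are $L^\infty(\mathbb Z_3^3\times\Omega)$ and $L(\mathbb Z^3)\bar\otimes L^\infty(\Omega)$. Together with known results, Theorem B determines all possible numbers of Cartan subalgebras.

**Corollary C.** *A cardinal is the number of unitary conjugacy classes of Cartan subalgebras of some separable II₁ factor if and only if it is finite, $\aleph_0$ or $2^{\aleph_0}$.*

The proof resembles the method by which Ioana and Shalom established rigidity of actions on homogeneous spaces ([IS13], building on [Io10]). They consider measures on $X\times X$ which approach the diagonal and are almost invariant in norm. The cocycle of the action becomes invisible in the limit. Unless the measures charge the diagonal, one obtains an invariant measure on a projective space, which is impossible.

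We work with an *unknown* Cartan subalgebra $B$, whose diagonal measure we view as the state $x\otimes y\mapsto\tau(E_B(x)E_B(y))$. Restricting this state to $L(H)$ gives a measure $\eta$ on a torus. If $\eta$ charges a generalized diagonal, then a new piece of $L(H)$ embeds into $B$. Otherwise we show that $\eta$ is absolutely continuous. This lets us represent approximations of the diagonal state by vectors, and push the Fourier supports of these vectors to a projective space. The passage to vectors follows the weak compactness argument of [OP10a]. The boundary argument which follows it is modeled on [Oz09] and [BIP21].

Two sections follow. The first collects criteria for conjugating abelian subalgebras. The second contains the proof of a general statement, Theorem D, from which the results above are deduced.

## Criteria for conjugacy

All tracial von Neumann algebras are assumed to have separable predual. We write $E_Q$ for the trace preserving conditional expectation onto $Q$, and $e_Q$ for the corresponding projection on $L^2$.

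**Definition ([Po06b, Theorem 2.1 and Corollary 2.3]).** For von Neumann subalgebras $P,Q$ of $(M,\tau)$, we write $P\prec_MQ$ if the following equivalent conditions hold.

**(a)** There are projections $p\in P$ and $q\in Q$, a unital normal $*$-homomorphism $\theta:pPp\to qQq$ and a non-zero partial isometry $v\in qMp$ with $\theta(x)v=vx$ for all $x\in pPp$.

**(b)** There is no sequence of unitaries $b_l\in P$ such that $\|E_Q(xb_ly)\|_2\to0$ for all $x,y\in M$.

**(c)** The algebra $P'\cap\langle M,e_Q\rangle$ contains a non-zero positive element of finite trace.

We will use the following four results.

**(F1)** If $A,B$ are Cartan subalgebras of a II₁ factor $M$ and $A\prec_MB$, then they are unitarily conjugate ([Po06a, Theorem A.1]).

**(F2)** If $P\prec_MQ$, then $Q'\cap M\prec_MP'\cap M$ ([Va08, Lemma 3.5]).

**(F3)** If $M=P\rtimes\Gamma$ for a trace preserving action of a non-abelian free group, then every regular amenable subalgebra $B\subset M$ satisfies $B\prec_MP$ ([PV14, Theorem 1.6]).

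**(F4)** Every projection in a finite von Neumann algebra is equivalent to a projection in any given maximal abelian subalgebra ([BO08, Corollary F.8]).

The next two propositions are standard in spirit (compare [Sp18]). We prove them in the form that we need.

**Proposition 1 (moving an abelian subalgebra into a Cartan subalgebra).** *Let $B$ be a Cartan subalgebra and $D$ a regular abelian subalgebra of a II₁ factor $M$. If $D\prec_MB$, then $uDu^*\subset B$ for some unitary $u\in M$.*

**Proposition 2 (normalizers in a crossed product).** *Let $M=N\rtimes\Gamma$ for a trace preserving action $\sigma$, and let $B\subset N$ be a Cartan subalgebra of $M$. Then for every $g\in\Gamma$ there is a unitary $w\in N$ with $w\sigma_g(B)w^*=B$. Moreover, $B$ is regular in $N\rtimes\Gamma_0$ for every subgroup $\Gamma_0<\Gamma$.*

*Proof of Proposition 1.* Let $\mathcal V$ be the set of partial isometries $v\in M$ with $v^*v\in D'\cap M$, $vv^*\in B$ and $vDv^*\subset B$. Put $\mathcal P=\{v^*v\mid v\in\mathcal V\}$.

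Suppose that $q\in B$ is a projection, $\theta:D\to Bq$ is a unital normal $*$-homomorphism, and $v$ is a partial isometry with $\theta(x)v=vx$ for all $x\in D$. Then $v^*v\in\mathcal P$. Indeed, $vv^*$ belongs to $\theta(D)'\cap qMq$, in which $Bq$ is maximal abelian. By (F4), some unitary $u$ of this algebra conjugates $vv^*$ into $Bq$, and then $uv\in\mathcal V$.

It follows that $\mathcal P$ contains a non-zero projection and is closed under taking subprojections in $D'\cap M$. It is also invariant under conjugation by $\mathcal N_M(D)$, a group which contains the unitaries of $D'\cap M$. Since $D$ is regular, the supremum of $\mathcal P$ is $1$. By comparison of projections, every non-zero projection of $D'\cap M$ dominates a non-zero element of $\mathcal P$.

Let $v\in\mathcal V$ be maximal with respect to extension. If $v$ is not unitary, choose $0\neq v_1\in\mathcal V$ with $v_1^*v_1\leqslant1-v^*v$. Since $B$ is regular, there is $u\in\mathcal N_M(B)$ such that $v_2=(1-vv^*)uv_1\neq0$. Then $v_2\in\mathcal V$ and $v+v_2\in\mathcal V$, contradicting maximality. $\square$

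*Proof of Proposition 2.* Let $\mathcal G_g$ be the set of elements of $Nu_g$ of the form $cu$, where $c\in B$ is a projection and $u\in\mathcal N_M(B)$. The orthogonal projection $\Pi_g:L^2(M)\to L^2(N)u_g$ is $B$-bimodular. Hence, for $u\in\mathcal N_M(B)$, the element $c=\Pi_g(u)u^*$ commutes with $B$, and so lies in $B$. Applying $\Pi_g$ to $\Pi_g(u)=cu$ gives $c^2=c$. Thus $\Pi_g(u)\in\mathcal G_g$, and therefore $\mathcal G_g$ spans a dense subspace of $L^2(N)u_g$.

Fix $x\in\mathcal G_g$. Extend $\{x\}$ to a maximal family in $\mathcal G_g$ with pairwise orthogonal left supports and pairwise orthogonal right supports, and let $v$ be its sum. Put $e=1-v^*v$ and $f=1-vv^*$. Maximality gives $f\mathcal G_ge=\{0\}$, hence $fN\sigma_g(e)=\{0\}$. On the other hand, $vu_g^*\in N$ is a partial isometry from $1-\sigma_g(e)$ to $1-f$, so $\sigma_g(e)$ and $f$ are equivalent in the finite algebra $N$. It follows that $e=f=0$.

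So $v\in Nu_g$ is a unitary normalizing $B$, and $x\in Bv$. Both assertions follow. $\square$

## Proofs

Our main results rest on the following theorem, in which $\Gamma$ need not be free. The groups $H$ and $K$ are as in the introduction, with $d\geqslant2m+1$.

**Theorem D.** *Let $\Gamma$ be a countable dense subgroup of a metrizable profinite group $\Omega$, acting on $H$ and $K$ through a surjective homomorphism $\Gamma\to SL_d(\mathbb Z)$. Let $M=L^\infty(K\times\Omega)\rtimes(H\rtimes\Gamma)$.*

*If $B\subset M$ is a Cartan subalgebra with $L^\infty(\Omega)\prec_MB$, then $B$ is unitarily conjugate to $A_V$ for some subspace $V\subset\mathbb Q^m$.*

*Remark.* The proof uses property (T) of $SL_d(\mathbb Z)$, but not of $\Gamma$. This is what allows us to combine it with (F3). We do not know whether the analogous statement holds for $m=1$ and $d=2$.

The notation below applies both to Theorem D and to Theorem B.

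- Put $D=L^\infty(\Omega)$, $R=L^\infty(K)\rtimes H$ and $P=R\bar\otimes D$. Then $M=P\rtimes_\sigma\Gamma$. Since $\Gamma$ acts freely on $\Omega$ and $R$ is a factor, $D'\cap M=P$ and $P'\cap M=D$.
- Given $V$, choose a complement to $V\cap\mathbb Z^m$ in $\mathbb Z^m$. This yields $SL_d(\mathbb Z)$-invariant splittings $H=H_0\oplus H_1$ and $K=K_0\times K_1$, with $H_0=H_V$.
- Accordingly $R=R_0\bar\otimes R_1$, where $R_i=L^\infty(K_i)\rtimes H_i=L(H_i)\rtimes\widehat K_i$. Both crossed products come from free actions. Hence $A_V=L(H_0)\bar\otimes L^\infty(K_1)\bar\otimes D$ is maximal abelian in $M$.
- Put $D_V=L(H_0)\bar\otimes D$ and $N_V=D_V'\cap M=L(H_0)\bar\otimes R_1\bar\otimes D=A_V\rtimes H_1$.
- Both $A_V$ and $D_V$ are normalized by the characters of $K$, by the unitaries $u_h$ for $h\in H$, and by the unitaries of $D$. So they are regular in $M$ whenever $H_V$ is $\Gamma$-invariant.

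We view $(\mathbb T^d)^q$ as the dual group of $\mathbb Z^d\otimes\mathbb Z^q$, with the diagonal action of $SL_d(\mathbb Z)$. For $0\neq c\in\mathbb Z^q$ we define the *generalized diagonal*
$$\Delta_c=\{(x_1,\dots,x_q)\in(\mathbb T^d)^q\mid c_1x_1+\dots+c_qx_q=0\}.$$
It is $SL_d(\mathbb Z)$-invariant, and it is the annihilator of $\mathbb Z^d\otimes c$.

The classification of invariant measures in the next proof is an elementary case of known results (see [Bu91] and [BQ13]).

**Lemma E.** *Let $d\geqslant3$ and $1\leqslant q<d$. Let $\eta_k$ be Borel probability measures on $(\mathbb T^d)^q$ which vanish on every $\Delta_c$ and satisfy $\|g_*\eta_k-\eta_k\|\to0$ for all $g\in SL_d(\mathbb Z)$. Then $\eta_k$ converges in norm to the Haar measure.*

*Proof.* Let $\lambda_k$ be a convex combination, with strictly positive weights, of all the translates of $\eta_k$. In the Koopman representations on $L^2(\lambda_k)$, the unit vectors $(d\eta_k/d\lambda_k)^{1/2}$ are almost invariant. By property (T) ([Ka67]), their distance to invariant unit vectors $\zeta_k$ tends to $0$. The probability measures $|\zeta_k|^2\lambda_k$ are invariant, vanish on every $\Delta_c$, and are asymptotic in norm to $\eta_k$. So it suffices to show that an invariant probability measure $\eta$ which vanishes on every $\Delta_c$ is the Haar measure.

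Fix $c\neq0$, and let $\kappa$ be the image of $\eta$ under $x\mapsto\sum_ic_ix_i\in\mathbb T^d$. This measure is invariant. It vanishes on torsion points, because $\eta(\Delta_{lc})=0$ for all $l\geqslant1$. For $l\geqslant1$, let $S_l\subset\mathbb T^d$ be the kernel of the character $(1,l,\dots,l^{d-1})$. Since $SL_d(\mathbb Z)$ is transitive on primitive vectors, every $S_l$ has the same $\kappa$-measure as $S=\{t\in\mathbb T^d\mid t_d=0\}$. Any $d$ of these characters are linearly independent, so a non-torsion point lies in at most $d-1$ of the sets $S_l$. Hence $\sum_l\kappa(S_l)\leqslant d-1$, which forces $\kappa(S)=0$.

A non-trivial character of $(\mathbb T^d)^q$ is a non-zero $d\times q$ integer matrix $\chi$, and $\widehat\eta(\chi)$ is unchanged by elementary row operations. As $q<d$, we may assume that the last row of $\chi$ is zero. Let $c$ be a non-zero row. Replacing the last row by $lc$ does not change $\widehat\eta(\chi)$. Averaging over $l=1,\dots,L$ and letting $L\to\infty$, we get $|\widehat\eta(\chi)|\leqslant\kappa(S)=0$. $\square$

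We now place ourselves in the setting of Theorem D. Fix a subspace $V$ of dimension $j<m$, and write $N=N_V$, $A=A_V$ and $C=L(H_0)$. Note that $C$ is central in $N$, and that $\sigma$ preserves $N$.

Let $B\subset N$ be an abelian von Neumann subalgebra containing $C$. Since multiplication $B\otimes_{\max}B\to B$ is a $*$-homomorphism, the formula
$$\delta(x\otimes y)=\tau(E_B(x)E_B(y))$$
defines a state on $N\otimes_{\max}N$. Both marginals of $\delta$ are equal to $\tau$.

Put $q=j+2(m-j)<d$, and identify $\widehat H_0\times\widehat H_1\times\widehat H_1$ with $(\mathbb T^d)^q$. Restricting $\delta$, we obtain a probability measure $\eta_B$ on this torus, with Fourier coefficients
$$\widehat\eta_B(h_0,h,h')=\delta(u_{h_0+h}\otimes u_{h'})=\tau\big(u_{h_0}E_B(u_h)E_B(u_{h'})\big).$$

**Lemma F.** *Assume that for every $g\in\Gamma$ there is a unitary $w\in N$ with $w\sigma_g(B)w^*=B$. If $\eta_B(\Delta_c)=0$ for all $0\neq c\in\mathbb Z^q$, then $B\prec_NA$.*

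*Proof.* Let $\Omega_k$ be open normal subgroups of $\Omega$ decreasing to $\{1\}$. Put
$$N_k=C\bar\otimes\big(\ell^\infty(K_1/3^kK_1)\rtimes H_1\big)\bar\otimes\ell^\infty(\Omega/\Omega_k),\qquad C_k=L(H_0\oplus3^kH_1).$$
The algebras $N_k$ increase, are $\sigma$-invariant, and have weakly dense union in $N$. We write $E_k=E_{N_k}$.

The subalgebra $C_k$ is central in $N_k$, and $N_k=F_k\otimes C_k$ with $F_k$ finite dimensional. Indeed, let $F_k$ be generated by $\ell^\infty(\Omega/\Omega_k)$ and the matrix units $1_{s+3^kK_1}u_{s-t}$, where $s,t$ run through representatives of $H_1/3^kH_1$.

If a state $\varphi$ on $N\otimes_{\max}N$ has both marginals equal to $\tau$, then the Cauchy–Schwarz inequality gives
$$\|\varphi\circ\mathrm{Ad}(u\otimes u)-\varphi\|\leqslant4\|u-1\|_2\quad\text{for every unitary }u\in N.\tag{a}$$
This applies to $\delta$, and also to the states $\delta_k=\delta\circ(E_k\otimes E_k)$.

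Fix $g\in\Gamma$, take $w$ as in the hypothesis, and put $\alpha=\mathrm{Ad}(w)\circ\sigma_g$. Since $\alpha$ commutes with $E_B$, we have $\delta\circ(\alpha\otimes\alpha)=\delta$. Choose unitaries $w_k\in N_k$ with $\|w_k-w\|_2\to0$, and put $\alpha_k=\mathrm{Ad}(w_k)\circ\sigma_g$. By (a),
$$\|\delta\circ(\alpha_k\otimes\alpha_k)-\delta\|\leqslant4\|w_k-w\|_2\to0.\tag{b}$$
As $\alpha_k$ commutes with $E_k$, the same bound holds with $\delta_k$ in place of $\delta$. A second application of (a) then gives
$$\|\delta_k\circ(\alpha\otimes\alpha)-\delta_k\|\leqslant8\|w_k-w\|_2\to0.\tag{c}$$

*Step 1. The measure $\eta_B$ is absolutely continuous with respect to the Haar measure.*

Let $\eta_k$ be the image of $\eta_B$ under the finite covering $p_k(y,s,t)=(y,3^ks,3^kt)$. This measure is the restriction of $\delta$ along the $*$-homomorphism which sends the character $(h_0,h,h')$ to $u_{h_0+3^kh}\otimes u_{3^kh'}\in C_k\otimes C_k$. Since $C_k$ is central in $N_k$, the automorphisms $\alpha_k$ and $\sigma_g$ agree on $C_k$. So (b) gives $\|g_*\eta_k-\eta_k\|\to0$, for every $g\in\Gamma$.

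The preimage under $p_k$ of a generalized diagonal is a generalized diagonal, so $\eta_k$ vanishes on all of them. By Lemma E, $\eta_k$ converges in norm to the Haar measure. If $S$ is a Haar null Borel set, then so is $p_k(S)$, and hence $\eta_B(S)\leqslant\eta_k(p_k(S))\to0$.

*Step 2. The states $\delta_k$ are given by almost invariant vectors.*

Write $N=C\bar\otimes P_1$, where $P_1=R_1\bar\otimes D$, and put $\widetilde N=C\bar\otimes P_1\bar\otimes P_1$. We identify $N$ with $C\bar\otimes P_1\otimes1$, and denote by $x\mapsto x'$ the embedding of $N$ onto $C\bar\otimes1\bar\otimes P_1$. The two copies of $N$ commute and generate $\widetilde N$. Thus $\pi(x\otimes y)=xy'$ defines a $*$-homomorphism $\pi:N\otimes_{\max}N\to\widetilde N$ with weakly dense range. By Kaplansky's density theorem, $\|\varphi\circ\pi\|=\|\varphi\|$ for every normal functional $\varphi$ on $\widetilde N$.

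Let $\widetilde N_k$ and $\widetilde C_k$ be the von Neumann algebras generated by $\pi(N_k\odot N_k)$ and $\pi(C_k\odot C_k)$, where $\odot$ is the algebraic tensor product. Then $\widetilde N_k=F_k\otimes F_k\otimes\widetilde C_k$, and $\widetilde C_k\subset L^\infty(\widehat H_0\times\widehat H_1\times\widehat H_1)$. For $z\in C_k\odot C_k$ we have
$$\delta(z)=\int\pi(z)\,d\eta_B.$$
For trigonometric polynomials this follows from $C\subset B$. It extends to all $z$ because, by Step 1, both sides are normal in each tensor factor.

Consequently, for $f\in F_k\otimes F_k$ we have
$$|\delta(fz)|\leqslant\|f\|\,\delta(z^*z)^{1/2}=\|f\|\,\|\pi(z)\|_{L^2(\eta_B)}.$$
So $\delta(fz)=\int\pi(z)\phi_f\,d\eta_B$ for some $\phi_f\in L^2(\eta_B)$. By Step 1, this is a normal functional of $\pi(z)$. Hence the restriction of $\delta$ to $N_k\odot N_k$ is the composition of $\pi$ with a normal functional on $\widetilde N_k$. Composing this functional with the expectation onto $\widetilde N_k$, we obtain a normal state $\varphi_k$ on $\widetilde N$ such that $\varphi_k\circ\pi=\delta_k$.

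Let $\xi_k\in L^2(\widetilde N)$ be the square root of the density of $\varphi_k$. For $x\in\widetilde N$, we also write $x$ for left multiplication by $x$, and we let $r(x)$ denote right multiplication by $x$. Let $S_g$ be the unitary on $L^2(\widetilde N)$ given by the diagonal action of $g$ on $C\bar\otimes P_1\bar\otimes P_1$. With $w$ and $\alpha$ as above, put
$$U_g=ww'\,r\big((ww')^*\big)\,S_g.$$
This unitary implements the automorphism of $\widetilde N$ which maps $xy'$ to $\alpha(x)\alpha(y)'$. By (c) and the Powers–Størmer inequality, $\|U_g\xi_k-\xi_k\|\to0$.

Moreover, for every unitary $b\in B$,
$$\langle b(b^*)'\xi_k,\xi_k\rangle=\delta_k(b\otimes b^*)=\|E_B(E_k(b))\|_2^2\to1.$$

Define a state on $\mathbb B(L^2(\widetilde N))$ by $\psi(T)=\lim_k\langle T\xi_k,\xi_k\rangle$, the limit being taken along a free ultrafilter. It has the following properties:

**(1)** $\psi(x)=\psi(r(x))=\tau(x)$ for all $x\in N$. Here we use that $\xi_k$ is self-adjoint.

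**(2)** $\psi$ is invariant under $\mathrm{Ad}(b(b^*)')$ for every unitary $b\in B$.

**(3)** $\psi$ is invariant under $\mathrm{Ad}(U_g)$ for every $g\in\Gamma$.

Let $\widetilde A\subset\widetilde N$ be generated by $A$ and the second copy of $N$. Then $\widetilde N=\widetilde A\rtimes H_1$. For $h\in H_1$, let $Q_h$ be the projection onto the closure of $\widetilde Au_h$. These projections sum to $1$, and commute with left and right multiplication by $\widetilde A$. They also satisfy $Q_hxQ_h=Q_hE_A(x)$ for all $x\in N$.

From now on we assume that $B\not\prec_NA$, and we derive a contradiction.

*Step 3. We have $\psi(Q_h)=0$ for every $h\in H_1$.*

Fix $L\geqslant1$. By condition (b) in the definition of $\prec$, there are unitaries $b_1,\dots,b_L\in B$ with $\|E_A(b_sb_t^*)\|_2\leqslant1/L$ whenever $s\neq t$. Put $T=\sum_sb_s^*Q_hb_s$. Since $Q_h$ commutes with the second copy of $N$, property (2) gives $\psi(T)=L\psi(Q_h)$. For $s\neq t$, property (1) and the Cauchy–Schwarz inequality give
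$$|\psi(b_s^*Q_hb_sb_t^*Q_hb_t)|=|\psi(b_s^*Q_hE_A(b_sb_t^*)b_t)|\leqslant\|E_A(b_sb_t^*)\|_2\leqslant1/L.$$
Thus $L^2\psi(Q_h)^2=\psi(T)^2\leqslant\psi(T^2)\leqslant2L$. Letting $L\to\infty$ proves the claim.

*Step 4. The state $\psi$ yields an invariant measure on a projective space.*

Let $\mathbb P$ be the projective space of $H_1\otimes\mathbb R$. For $f\in C(\mathbb P)$, put $T_f=\sum_{h\neq0}f([h])Q_h$. By Step 3 we have $\psi(T_1)=1$. So there is a probability measure $\zeta$ on $\mathbb P$ with $\int f\,d\zeta=\psi(T_f)$. We claim that $\zeta$ is $\Gamma$-invariant.

Let $\mathcal K$ be the norm closed linear span of the operators $Q_hTQ_{h'}$, with $h,h'\in H_1$ and $T$ bounded. By Step 3, $\psi$ vanishes on $\mathcal K$. Let $\mathcal A\subset N$ be the C\*-algebra generated by $A$ and $\{u_h\mid h\in H_1\}$. For $x\in\mathcal A$, the operators $x$ and $r(x)$ multiply $\mathcal K$ into itself on either side, and they commute with $T_f$ modulo $\mathcal K$. It is enough to check this on generators. It is clear for $x\in A$. For $x=u_{h'}$ it holds because $f([h+h'])-f([h])\to0$ as $h\to\infty$.

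It follows that for every unitary $v\in\mathcal A$,
$$\psi\big(\mathrm{Ad}(v\,r(v^*))(T_f)\big)=\psi(T_f).\tag{d}$$
By (1), replacing $v$ with another unitary $v_1\in N$ changes the left side of (d) by at most $4\|f\|_\infty\|v-v_1\|_2$. The unitaries of $\mathcal A$ are $\|\cdot\|_2$-dense in those of $N$. Hence (d) holds for all unitaries $v\in N$.

Now $S_gT_fS_g^*=T_{f\circ g^{-1}}$, and this operator commutes with left and right multiplication by $w'$. Using (3) and (d), we conclude that
$$\psi(T_f)=\psi(U_gT_fU_g^*)=\psi\big(\mathrm{Ad}(w\,r(w^*))(T_{f\circ g^{-1}})\big)=\psi(T_{f\circ g^{-1}}).$$
This proves the claim.

However, $SL_d(\mathbb Z)$ preserves no probability measure on $\mathbb P$. To see this, view $H_1\otimes\mathbb R$ as a space of matrices with $d$ rows. Let $O_t\subset\mathbb P$ be the open set where row $t$ is non-zero. Under the powers of an elementary matrix which adds row $t$ to another row, every point of $O_t$ converges to a point outside $O_t$. By Poincaré recurrence, $\zeta(O_t)=0$. Since the sets $O_t$ cover $\mathbb P$, we have reached a contradiction. $\square$

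*Proof of Theorem D.* In the present setting $H_V$ is $\Gamma$-invariant for every $V$. So $D_V$ is regular in $M$, and $A_V$ is a Cartan subalgebra.

By hypothesis, $D_{\{0\}}=D\prec_MB$. Choose $V$ of maximal dimension $j$ such that $D_V\prec_MB$. By Proposition 1, after a unitary conjugation we may assume that
$$D_V\subset B\subset D_V'\cap M=N_V.$$
If $j=m$, then $D_V=A_V$ is maximal abelian, and so $B=A_V$.

Assume that $j<m$. Since $R_0=L(H_0)\rtimes\widehat K_0$, we have $M=N_V\rtimes(\widehat K_0\rtimes\Gamma)$. By Proposition 2, $B$ satisfies the first assumption of Lemma F. We claim that it also satisfies the second one.

Suppose that $\eta_B(\Delta_c)>0$ for some non-zero $c=(c_0,a,b)$. Here $c_0\in V\cap\mathbb Z^m$, while $a$ and $b$ lie in the chosen complement. The marginal of $\eta_B$ on $\widehat H_0$ is the Haar measure, so $a$ and $b$ are not both zero. By symmetry we may assume that $a\neq0$.

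Let $I_L=\{1,\dots,L\}^d\subset\mathbb Z^d$. As $\Delta_c$ is the annihilator of $\mathbb Z^d\otimes c$, we have
$$\eta_B(\Delta_c)=\lim_L\frac1{|I_L|}\sum_{v\in I_L}\tau\big(u_{v\otimes c_0}E_B(u_{v\otimes a})E_B(u_{v\otimes b})\big).$$
Each summand has modulus at most $\|E_B(u_{v\otimes a})\|_2$.

By the mean ergodic theorem, the averages over $I_L$ of $u_{v\otimes a}e_Bu_{v\otimes a}^*$ converge in $L^2(\langle M,e_B\rangle,\mathrm{Tr})$. Their limit $z$ satisfies $0\leqslant z\leqslant1$ and $\mathrm{Tr}(z)\leqslant1$, and it commutes with $L(\mathbb Z^d\otimes a)$. Moreover,
$$\mathrm{Tr}(ze_B)=\lim_L\frac1{|I_L|}\sum_{v\in I_L}\|E_B(u_{v\otimes a})\|_2^2\geqslant\eta_B(\Delta_c)^2>0,$$
so $z\neq0$. The algebra $D_V$ commutes with $e_B$ and with $L(H)$, and hence with $z$.

Put $W=V+\mathbb Qa$. The subgroup $H_V+\mathbb Z^d\otimes a$ has finite index in $H_W$. Summing $u_hzu_h^*$ over coset representatives, we get a non-zero positive element of finite trace which commutes with $D_W$. Thus $D_W\prec_MB$. This contradicts the maximality of $j$ and proves the claim.

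Lemma F now gives $B\prec_{N_V}A_V$, hence $B\prec_MA_V$. The conclusion follows from (F1). $\square$

We turn to the statements of the introduction, beginning with a choice of $\Gamma$ and $\rho$. The matrices
$$x=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad y=\begin{pmatrix}1&0\\2&1\end{pmatrix}$$
freely generate a free group. Let $l$ be prime to $3$ and large enough that $SL_d(\mathbb Z)\times\Sigma$ is generated by $l-1$ elements. Let $\Gamma$ be the group freely generated by $x^l$ and the elements $x^iyx^{-i}$ for $0\leqslant i<l$. Define $\rho$ by sending $x^l$ and $y$ to the identity, and the other $l-1$ free generators to a generating set. The closure of $\langle x^l,y\rangle$ in $\Omega=SL_2(\mathbb Z_3)$ contains all elementary matrices. So $\ker\rho$ is dense in $\Omega$.

We will also use the following observation. If $V$ is $\Sigma$-invariant and $h\in H\setminus H_V$, then
$$\lim_{k\to\infty}\|E_{A_V}(y_1u_{kh}y_2)\|_2=0\quad\text{for all }y_1,y_2\in M.\tag{e}$$
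Indeed, $A_V\subset L^\infty(K\times\Omega)\rtimes H_V$, the subgroup $H_V$ is normal in $H\rtimes\Gamma$, and $H/H_V$ is torsion free. For the same reasons, (e) holds for an arbitrary subspace $V$ when $y_1,y_2\in P$.

*Proof of Theorem B.* If $V$ is $\Sigma$-invariant, then $H_V$ is $\Gamma$-invariant, so $A_V$ is a Cartan subalgebra of $M$. If $V$ and $W$ are $\Sigma$-invariant and $W\not\subset V$, then (e) gives $A_W\not\prec_MA_V$. Hence the map in the statement is well defined and injective.

Let $B\subset M$ be any Cartan subalgebra. By (F3) we have $B\prec_MP$. By (F2), it follows that $D=P'\cap M\prec_MB$. By Proposition 1, we may assume that $D\subset B\subset P$.

Put $\Gamma_0=\rho^{-1}(SL_d(\mathbb Z)\times\{1\})$. This group contains $\ker\rho$, so it is dense in $\Omega$. By Proposition 2, $B$ is a Cartan subalgebra of $P\rtimes\Gamma_0$. Theorem D, applied to $\Gamma_0$, shows that $B$ is unitarily conjugate to $A_V$ for some subspace $V$.

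In particular, $A_V$ is a Cartan subalgebra of $M$. It remains to see that $V$ is $\Sigma$-invariant. Let $g\in\Gamma$ and $h\in H_V$. By Proposition 2, there is a unitary $w\in P$ such that $wu_{kgh}w^*\in A_V$ for all $k$. By (e), this forces $gh\in H_V$. Thus $H_V$ is $\Gamma$-invariant, as required. $\square$

*Proof of Theorem A.* Let $m=n-1$, and let $\Sigma$ be generated by the unipotent Jordan block $J$ of size $m$. The $\Sigma$-invariant subspaces of $\mathbb Q^m$ are the $n$ subspaces $V_j=\ker(J-1)^j$, for $0\leqslant j\leqslant m$. The first assertion therefore follows from Theorem B.

For the second assertion, call a subalgebra $Q\subset M$ *rigid* if the inclusion has the relative property (T) of [Po06a]. For Cartan subalgebras $B_1,B_2$, write $B_1\preceq B_2$ if every rigid $Q\subset B_1$ satisfies $Q\prec_MB_2$. This relation depends only on the unitary conjugacy classes of $B_1$ and $B_2$, and it is preserved by $\mathrm{Aut}(M)$. We claim that for $\Sigma$-invariant subspaces $V$ and $W$,
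$$A_W\preceq A_V\iff W\subset V.$$

Assume that $W\subset V$, and let $Q\subset A_W$ be rigid. With $\Omega_k$ as in the proof of Lemma F, put
$$M_k=\ell^\infty(K/3^kK\times\Omega/\Omega_k)\rtimes(H\rtimes\Gamma).$$
The expectations $E_{M_k}$ converge pointwise to the identity. By [Po06a, Proposition 4.1], they converge uniformly on the unit ball of $Q$. Since $E_{M_k}(A_W)\subset L(H_W)\otimes F$ for a finite dimensional algebra $F$ depending on $k$, we get $Q\prec_ML(H_W)$. As $L(H_W)\subset A_V$, it follows that $Q\prec_MA_V$.

Conversely, assume that there is $a\in(W\cap\mathbb Z^m)\setminus V$. A free subgroup of finite index in $SL_2(\mathbb Z)\subset SL_d(\mathbb Z)\times\{1\}$ lifts to a subgroup $\Gamma_1<\Gamma$. The pair $\big((\mathbb Z^2\otimes a)\rtimes\Gamma_1,\ \mathbb Z^2\otimes a\big)$ has the relative property (T) ([Ma82], [Bu91]). So $Q=L(\mathbb Z^2\otimes a)\subset A_W$ is rigid in $M$, by [Po06a, Propositions 4.6 and 5.1]. By (e), $Q\not\prec_MA_V$. This proves the claim.

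An automorphism of $M$ thus permutes the $n$ classes $[A_{V_0}],\dots,[A_{V_m}]$ while preserving their linear order. Hence it fixes each of them. $\square$

*Proof of Corollary C.* The values $0$ and $1$ occur by [Vo96] and [OP10a], and the other finite values occur by Theorem A. The value $\aleph_0$ is obtained from Theorem B with $m=2$ and $\Sigma=\{1\}$.

By [SV12], the Cartan subalgebras of a separable II₁ factor form a standard Borel space on which unitary conjugacy is a Borel equivalence relation. By Silver's theorem ([Si80]), the number of classes is therefore either at most $\aleph_0$ or equal to $2^{\aleph_0}$. The last value is attained by the examples of [SV12]. $\square$
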